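# Exact Proportional Division with a Linear Number of Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a zero-error randomized protocol that divides a cake exactly proportionally among $n$ agents using $O(n)$ Robertson–Webb queries in expectation, counting both cuts and evaluations. The same holds for chores. This is optimal. It improves the $O(n\log n)$ bound of Even and Paz (1984), which is tight for deterministic protocols. The protocol extends to arbitrary real entitlements.

## 1. Introduction

Each of $n$ agents has a private nonatomic probability measure $v_i$ on $[0,1]$. A partition $(X_1,\dots,X_n)$ into finite unions of intervals is *proportional* if every agent has $v_i(X_i)\ge 1/n$ (for a cake) or $v_i(X_i)\le 1/n$ (for a chore). How many queries in the Robertson–Webb model [11] are needed to find one?

### Previous results

The deterministic complexity is $\Theta(n\log n)$. The upper bound is due to Even and Paz [8]. The lower bound was proved by Woeginger and Sgall [12] for connected pieces, by Edmonds and Pruhs [5] for general pieces, and by Farhadi and Hajiaghayi [9] for chores.

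The randomized complexity has remained open. Lower bounds of $\Omega(n\log n)$ are known in two restricted models:

- when cuts have limited precision (Edmonds and Pruhs [5]);
- when each agent must receive a single interval (Arndt, Pruhs and Tran [2], 2026).

Linear upper bounds are known for two relaxations:

- If each agent needs only a constant fraction of its share, $O(n)$ randomized queries suffice [6, 7].
- If evaluations are free, $O(n)$ cuts suffice. The randomized protocol of [8] uses $O(n\log n)$ evaluations. The deterministic protocol of Arndt, Im, Moseley and Pruhs [1] (2026) uses $O(n^2)$.

For the unrestricted, exact problem, the best previous bound was, to our knowledge, still $O(n\log n)$.

### New results

**Theorem 1.** *For both cakes and chores, there is a randomized protocol that uses $O(n)$ queries in expectation on every input and returns an exactly proportional allocation with probability one. The allocation has $O(n)$ intervals in total.*

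This is optimal. Let $n\ge2$ and let all agents be uniform. Suppose a protocol leaves agent $i$ unqueried with positive probability. By countability, there is a fixed rational interval that, with positive probability, also lies outside $X_i$ (cake) or inside $X_i$ (chore). Concentrating $v_i$ on that interval makes the protocol err. So the zero-error randomized complexity of both problems is $\Theta(n)$. By [2], disconnected pieces are necessary to achieve this for cakes.

Theorem 1 is the case $w_i=1/n$ of the following.

**Theorem 2.** *Let $w_1,\dots,w_n>0$ be real entitlements with sum $1$. An allocation with $O(n)$ intervals and $v_i(X_i)\ge w_i$ for all $i$ can be found with zero error using*
$$O\!\left(n\log\frac{2}{n\,w_{\min}}\right)$$
*expected queries. The same holds for chores, with $v_i(X_i)\le w_i$.*

For rational entitlements with common denominator $D$, this gives $O(n\log(2D/n))$, compared with the deterministic $O(n\log D)$ of Cseh and Fleiner [4]. For irrational entitlements, deterministic protocols admit no finite worst-case bound at all (Brandl and Mackenzie [3]).

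These are query bounds. As usual, exact real computation is free. Our constants are very large, and we make no claim about running time.

### Method

Farhadi and Hajiaghayi [9] proved their lower bound using the *dual* of a valuation, which is its inverse distribution function. Dualizing exchanges cuts with evaluations and value with length. A similar object appears in our upper bound.

In Section 3 we dualize one agent with respect to another. Random sampling in the dual then splits an interval between the two agents in any prescribed real ratio. As a result, sparse fractional allocations can be realized exactly.

We then construct a sparse fractional allocation in rounds, each of which fully serves a constant fraction of the agents. A round first finds prices at which some agents are willing to hold the resource (Section 6). Other agents then trade with them (Section 7). Trades are found by sampling uniformly in dual coordinates, as in the random quantile pieces of [6]. Gains and losses are compared with medians determined by the instance, so no accuracy parameter is needed.

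## 2. Model and notation

The query $\mathrm{Eval}_i(x,y)$ returns $v_i([x,y])$. The query $\mathrm{Cut}_i(x,r)$ returns the least $y\ge x$ with $v_i([x,y])=r$. A protocol may draw uniform real numbers. If $u$ is uniform on $[0,1]$, then $\mathrm{Cut}_i(0,u)$ has distribution $v_i$.

An *allocation* $X$ of an interval partitions it into finitely many subintervals and assigns each to an agent. Its *size* $|X|$ is the number of subintervals. Endpoints have value zero and are ignored. Logarithms are base 2.

To treat both problems together, put $\sigma=1$ for cakes and $\sigma=-1$ for chores. Write
$$x\succeq y\iff \sigma x\ge\sigma y,\qquad \langle x\rangle=\max\{0,\sigma x\}.$$
We read $x\succeq y$ as "$x$ is at least as good as $y$", and write $\succ$ for the strict relation. The goal is $v_i(X_i)\succeq w_i$.

## 3. Realizing fractional allocations

**Lemma 3 (two agents).** *Let $I$ be an interval and $0<\alpha<1$. With $O(\log(1/\min\{\alpha,1-\alpha\}))$ expected queries, one can find an allocation of $I$ of size at most $7$ with*
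$$v_1(X_1)\succeq\alpha\,v_1(I),\qquad v_2(X_2)\succeq(1-\alpha)\,v_2(I).$$

*Proof.* For chores, solve the cake problem with the shares exchanged, and then exchange the pieces. So consider a cake, and assume by symmetry that $\alpha\le1/2$. Whenever one agent values the current interval at zero, give it to the other and stop.

While $\alpha<1/4$, let agent 1 halve the interval. Give agent 2 the half it prefers, and continue on the other half with $2\alpha$ in place of $\alpha$. A solution of the new problem solves the old one. After $O(\log(1/\alpha))$ steps, the parts given away form at most two intervals. It remains to handle $\alpha\in[1/4,1/2]$ with four cut points and $O(1)$ expected queries.

Write $I=[a,b]$ and normalize $v_1(I)=v_2(I)=1$. Put $Q(u)=\mathrm{Cut}_1(a,u)$ for $u<1$, and $Q(1)=b$. The dual of $v_1$ relative to $v_2$ is
$$v^*(x,y)=v_2([Q(x),Q(y)]).$$
When $v_2$ is length, this is the dual of [9].

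Let $\Phi(u)=v^*(0,u)-u$. It is measurable and can be evaluated with two queries. Since $\Phi(0)=\Phi(1)=0$, it is a function on the circle $\mathbb R/\mathbb Z$. A positively oriented arc $[x,y]$ of length $\ell$ corresponds under $Q$ to a piece worth $\ell$ to agent 1 and $\ell+\Phi(y)-\Phi(x)$ to agent 2. Nonoverlapping arcs give nonoverlapping pieces.

Sample 15 uniform points on the circle. Among them, let $x$ maximize $\Phi$ and let $y$ minimize it. Let $\ell\in[0,1)$ be the length of $[x,y]$.

- If $\ell\ge\alpha$, draw $\tau$ uniformly from $[0,\alpha]$. Put $y'=x+\tau$ and $x'=y-(\alpha-\tau)$, and take the arcs $[x,y']$ and $[x',y]$.
- If $\ell<\alpha$, draw $\tau$ uniformly from $[0,1-\alpha]$. Put $x'=y+\tau$ and $y'=x'+\alpha-\ell$, and take the arcs $[x,y]$ and $[x',y']$.

In both cases the arcs do not overlap. The resulting piece is worth exactly $\alpha$ to agent 1, and to agent 2 it is worth
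$$\alpha+\bigl(\Phi(y')-\Phi(x)\bigr)+\bigl(\Phi(y)-\Phi(x')\bigr).$$

By exchangeability, the set $\{u:\Phi(u)>\Phi(x)\}$ has expected length at most $1/16$. Given the samples, $y'$ has density at most $4$. Hence $\Pr[\Phi(y')>\Phi(x)]\le1/4$. Likewise $\Pr[\Phi(x')<\Phi(y)]\le1/4$.

So with probability at least $1/2$, the piece is worth at most $\alpha$ to agent 2. Test this, and repeat until it holds. Give the piece to agent 1 and the rest to agent 2. ∎

**Lemma 4 (mixing).** *Let $X^1,X^2,\dots$ be finitely many allocations of an interval, with coefficients $\beta_\ell>0$ summing to $1$. Place them at the leaves of a binary tree. Suppose leaf $\ell$ has depth $e_\ell$, and that at each of its ancestors both subtrees have total coefficient at least $\delta_\ell\in(0,1]$. Then one can find an allocation $Z$ with*
$$v_i(Z_i)\succeq\sum_\ell\beta_\ell\,v_i(X_i^\ell)\quad\text{for all }i,\qquad |Z|\le\sum_\ell7^{e_\ell}|X^\ell|,$$
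*using $O\bigl(\sum_\ell7^{e_\ell}|X^\ell|\log(2/\delta_\ell)\bigr)$ expected queries.*

*Proof.* To mix two allocations $X,Y$ in the ratio $\alpha:(1-\alpha)$, take their common refinement, which has at most $|X|+|Y|$ intervals. On each interval whose two owners differ, apply Lemma 3 to those owners.

Do this at every internal node, from the bottom up, in the ratio of the total coefficients of its two subtrees. A leaf's contribution to the size grows by a factor of at most 7 per level. Summing the geometric series for each leaf gives the query bound. ∎

Suppose $[0,1]$ is partitioned into intervals $I_1,\dots,I_k$, called *cells*, and write $v_{ij}=v_i(I_j)$. A *fractional allocation* is a matrix $x_{ij}\ge0$ with $\sum_i x_{ij}=1$ for each $j$. For positive integers $N=(N_j)$ and $R\ge1$, call it *$(N,R)$-sparse* if each column $j$ has at most $N_j$ nonzero entries, all at least $1/(RN_j)$.

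**Corollary 5.** *Given an $(N,R)$-sparse $x$, one can find an allocation $X$ of size $O(\sum_jN_j^4)$ with $v_i(X_i)\succeq\sum_jx_{ij}v_{ij}$ for all $i$, using $O(\log(2R)\sum_jN_j^4)$ expected queries.*

*Proof.* In cell $j$, use a balanced tree to mix the allocations that give the whole cell to one agent. Since $\log7<3$, we have $N_j7^{\lceil\log N_j\rceil}\log(2RN_j)=O(N_j^4\log(2R))$. The size bound follows in the same way. ∎

## 4. Reduction to one round

**Proposition 6.** *There are absolute constants $c\in(0,1)$ and $n_0$ with the following property. Suppose $n\ge n_0$ and $w_{\max}/w_{\min}\le R$. With $O(n\log(2R))$ expected queries, one can find an allocation $X$ of size $O(n)$, a number $\lambda\in[c/R,1/2]$, and credits $u_i\ge0$ such that:*

*(a) $v_i(X_i)\succeq u_i$ for every $i$;*

*(b) $\sum_i u_i\succeq1$;*

*(c) every agent has either $\lambda u_i=w_i$, in which case we say it retires, or $\lambda u_i\le w_i/2$. Between $cn$ and $n/2$ agents retire.*

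*Proof of Theorem 2 from Proposition 6.* Replace agent $i$ by $\lceil nw_i\rceil$ copies that share its entitlement equally. There are at most $2n$ copies, and their entitlements lie in $[w_{\min}/2,1/n]$. It therefore suffices to prove the bound $O(n\log(2R))$ when $w_{\max}/w_{\min}\le R$.

Apply the proposition. Put $w_i'=w_i-\lambda u_i$ and $W=\sum_iw_i'>0$. By (b), $1-\lambda\succeq W$. Together with (a), this gives
$$\lambda v_i(X_i)+(1-\lambda)\frac{w_i'}{W}\succeq w_i. \tag{1}$$

Repeat with the agents that did not retire, using entitlements $w_i'/W$, again on the *whole* interval $[0,1]$. By (c), round $\ell$ has $n_\ell\le(1-c)^{\ell-1}n$ agents and entitlement ratio at most $2^{\ell-1}R$. It produces an allocation $X^\ell$ of size $O(n_\ell)$ and a number $\lambda_\ell$. Once fewer than $n_0$ agents remain, finish with a round that has $\lambda_\ell=1$ and applies Corollary 5 to a single cell, with the entitlements as fractions.

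The coefficients $\beta_\ell=\lambda_\ell\prod_{t<\ell}(1-\lambda_t)$ sum to 1 and satisfy $\beta_\ell\ge c\,4^{-\ell}/R$. Backward induction using (1) gives
$$\sum_\ell\beta_\ell\,v_i(X_i^\ell)\succeq w_i.$$

We realize this combination by Lemma 4. For each $t\ge0$, put the rounds with $2^t\le\ell<2^{t+1}$ in a balanced tree. Attach these trees to a path in order of increasing $t$. Then $e_\ell\le2\log\ell+1$, so $7^{e_\ell}\le7\ell^6$. At every ancestor of leaf $\ell$, both subtrees contain a leaf of index at most $2\ell$. We may therefore take $\delta_\ell=c\,4^{-2\ell}/R$.

The expected cost of all rounds and of the mixing is
$$O\Bigl(\sum_{\ell\ge1}(1-c)^{\ell-1}n\,\ell^6(\ell+\log R)\Bigr)=O(n\log(2R)).$$
The final size is $O(\sum_\ell\ell^6n_\ell)=O(n)$. ∎

The rest of the paper proves Proposition 6. We describe a *trial* that uses $O(n)$ queries and, with probability bounded below by an absolute constant, finds a suitable fractional allocation. The protocol can recognize success.

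## 5. Cells and probes

Let $k=\lfloor\kappa n\rfloor$, where $\kappa>0$ is a small absolute constant fixed in Section 6. The constant $n_0$ is chosen sufficiently large after $\kappa$.

**Cells.** Let $\mu=\frac1n\sum_iv_i$. One query to a random agent samples a point from $\mu$. A trial begins by sampling $k-1$ independent points, which cut $[0,1]$ into $k$ cells. The masses $\mu_j=\mu(I_j)$ are distributed as uniform spacings, so
$$\mathbb E\mu_j^4=\frac{24}{k(k+1)(k+2)(k+3)}.$$
By Markov's inequality, with probability at least $1/2$,
$$\sum_j(k\mu_j)^4\le48k. \tag{2}$$
For the analysis of the success probability, fix cells satisfying (2).

**Probes.** Let $p=(p_j)$ be a known vector of nonnegative *prices*, and put $|p|=\sum_jp_j$. To *probe* agent $i$ at prices $p$, choose cell $j$ with probability
$$\frac{v_{ij}+\mu_j+1/k+p_j}{3+|p|}$$
and evaluate $v_{ij}$. This distribution is a mixture of four that we can sample, so a probe costs at most two queries. Different agents are probed independently.

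**Slots.** Slots are used only in the analysis. Given a positive multiple $m$ of $k$, regard cell $j$ as
$$z_j=\lfloor m(\mu_j+p_j+1/k)\rfloor$$
identical *slots*, each a $1/z_j$ fraction of the cell. A slot $t$ of cell $j$ has value $V_{it}=v_{ij}/z_j$ to agent $i$ and price $\pi_t=p_j/z_j$. A probe of cell $j$ is deemed to *hit* a uniformly random slot of that cell.

Since $m(\mu_j+p_j)\le z_j\le m(\mu_j+p_j+1/k)$, we have
$$\pi_t\le\frac1m,\qquad\sum_iV_{it}\le\frac nm,\qquad\Pr[i\text{ hits }t]\ge\frac{V_{it}+1/m}{3+|p|}. \tag{3}$$

**Lemma 7 (collisions).** *Suppose agents independently propose at most one slot each, with $i$ proposing $t$ with probability $r_{it}$. Suppose $\sum_ir_{it}\le1/2$ for every $t$. Let $g_{it}\ge0$ be gains with $G=\sum_{i,t}r_{it}g_{it}>0$ and $g_{it}\le20G$. Then with probability at least $1/336$, the proposals that are alone in their slots have total gain at least $G/4$.*

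*Proof.* Let $Z$ be that total gain. Given that $i$ proposes $t$, it is alone with probability at least $1/2$. So $\mathbb EZ\ge G/2$.

The total gain of all proposals is at least $Z$. It has mean $G$ and variance at most $20G^2$, so $\mathbb EZ^2\le21G^2$. The Paley–Zygmund inequality gives
$$\Pr[Z\ge\mathbb EZ/2]\ge\frac{(\mathbb EZ)^2}{4\,\mathbb EZ^2}\ge\frac1{336}.\qquad∎$$

**Lemma 8 (finding surplus).** *Let $0<\varepsilon\le1$ satisfy $\varepsilon n\ge(3+|p|)m$, and let $T\ge0$. Let $A$ be a set of at least $n/5$ agents. Suppose each $i\in A$ has a weight $\omega_i>0$ and a set $S_i$ of slots with*
$$\omega_i\sum_{t\in S_i}\langle V_{it}-\pi_t\rangle\ge T,$$
*and that every slot lies in at most $\varepsilon n$ of the sets $S_i$. Put $U=2/(\varepsilon m)$ and $\widehat V_{it}=\min\{V_{it},U\}$.*

*Probe each agent of $A$ once. With probability at least $1/336$, there is a matching $M$ of agents to slots they hit such that $V_{it}\succeq\widehat V_{it}$ for all $(i,t)\in M$, and*
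$$\sum_{(i,t)\in M}\omega_i\,\sigma(\widehat V_{it}-\pi_t)\ge\frac{T}{160\,\varepsilon}.$$

*Proof.* If $T=0$, take $M$ empty. Otherwise, for $i\in A$ and $t\in S_i$ put
$$r_{it}=\frac{\max\{1,V_{it}/U\}}{4\varepsilon n}=\max\Bigl\{\frac1{4\varepsilon n},\frac{mV_{it}}{8n}\Bigr\},\qquad g_{it}=\omega_i\langle\widehat V_{it}-\pi_t\rangle.$$
Put $r_{it}=g_{it}=0$ for all other pairs.

By (3) and the hypothesis on $n$, we have $r_{it}\le\Pr[i\text{ hits }t]$. So randomly discarding hits produces independent proposals with probabilities $r_{it}$. Also by (3), $\sum_ir_{it}\le1/4+1/8$.

For $t\in S_i$ we claim that
$$r_{it}g_{it}\ge\frac{\omega_i\langle V_{it}-\pi_t\rangle}{8\varepsilon n}.$$
This is immediate if $V_{it}\le U$. Suppose $V_{it}>U$, and note that $\pi_t\le U/2$. For chores the right side is zero. For cakes the left side is at least $\omega_iV_{it}/(8\varepsilon n)$. This proves the claim.

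Scale down each agent's gains so that $\sum_tr_{it}g_{it}=T/(8\varepsilon n)$. Since $r_{it}\ge1/(4\varepsilon n)$ on $S_i$, every gain is now at most $T/2$. Also $G=|A|T/(8\varepsilon n)\ge T/(40\varepsilon)$, so $g_{it}\le20G$.

Apply Lemma 7, and let $M$ consist of the lone proposals with positive gain. For cakes, $V_{it}\succeq\widehat V_{it}$ always holds. For chores, positive gain means $\widehat V_{it}<\pi_t<U$, so $\widehat V_{it}=V_{it}$. ∎

## 6. Building a market

Let $H$ be the $\lceil n/2\rceil$ agents with the largest entitlements. A *market* is a fractional allocation $y$ of the cells among $H$, together with credits $b_{ij}\ge0$, such that:

- **(M1)** $y_{ij}v_{ij}\succeq b_{ij}$, and $b_{ij}=0$ whenever $y_{ij}=0$;
- **(M2)** $\sum_{i,j}b_{ij}=1$;
- **(M3)** $\sum_jb_{ij}\le1/(96k)$ for every $i$;
- **(M4)** $y$ is $(N,1)$-sparse for some $N$ with $\sum_jN_j^4\le n$.

Without further queries, the protocol can find a market supported on pairs $(i,j)$ that it has already evaluated, if one exists. There are finitely many choices of $N$ and of the support, and each gives a linear feasibility problem. It therefore suffices to prove existence, and the proof may use quantities that the protocol does not know.

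**Lemma 9.** *Given (2), a procedure using $O(n)$ queries finds a market with probability bounded below by an absolute constant.*

*Proof.* Put $\varepsilon=1/320$ and $m=2^{15}k$. Fix a constant $s\ge10$ with $\Pr[\mathrm{Bin}(s-5,\varepsilon)<5]\le1/10$. The procedure has three steps.

1. Draw $s$ *reference agents* independently and uniformly from $H$, and evaluate every cell for each. Let $p_j$ be the fifth best of their $s$ values for cell $j$, in the order $\succeq$.
2. Put $E_j=\{i\in H:v_{ij}\succeq p_j\}$ and $o_j=\lfloor m(p_j+1/k)\rfloor$. For each $j$, draw $o_j$ pairs of independent uniform elements of $E_j$, by evaluating random agents of $H$ and rejecting those outside $E_j$. Abort the trial if this step needs more than $n$ queries.
3. Probe every agent of $H$ once at prices $p$.

Note that $|p|\le s$ and that each $E_j$ is nonempty. We use the slots defined by $p$ and $m$. In particular, $o_j\le z_j$.

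**Moment bounds.** A uniform agent of $H$ has expected value at most $2\mu_j$ for cell $j$. If $p_j\ge a$, then at least five references value the cell at $a$ or more, for either sign $\sigma$. Hence
$$\Pr[p_j\ge a]\le(2s\mu_j/a)^5,$$
which gives $\mathbb Ep_j^4=O(\mu_j^4)$.

Put $\xi_j=|E_j|/|H|$. At most $a|H|$ agents $i\in H$ satisfy $|\{i'\in H:v_{i'j}\succeq v_{ij}\}|\le a|H|$. If $\xi_j\le a$, then five references are among these agents. Hence $\Pr[\xi_j\le a]\le(sa)^5$, which gives $\mathbb E\xi_j^{-2}=O(1)$.

By (2) and Markov's inequality, there is an absolute constant $C$, independent of $\kappa$, such that with probability at least $1-1/128$,
$$\sum_j\bigl(z_j^4+\xi_j^{-2}\bigr)\le Ck. \tag{4}$$
Now fix $\kappa$ small enough that
$$20Ck\le n,\qquad(3+s)m\le\varepsilon n,\qquad192k\le n.$$

**The prices are not too poor.** Let $\theta_j$ be the $\lceil\varepsilon|H|\rceil$-th best of the values $(v_{ij})_{i\in H}$. At least $\varepsilon|H|$ agents of $H$ have $v_{ij}\succeq\theta_j$, and at most $\varepsilon n$ have $v_{ij}\succ\theta_j$. Define
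$$D_i=\sum_j\langle\theta_j-v_{ij}\rangle,\qquad L=\sum_j\langle\theta_j-p_j\rangle,$$
and let $D$ be a median of $(D_i)_{i\in H}$. We claim that
$$\Pr[L\le D]\ge1/64. \tag{5}$$

With probability at least $1/32$, each of the first five references has $D_i\le D$. Fix five such references. The price $p_j$ is at least as good as the worst of their five values. So $\langle\theta_j-p_j\rangle$ is at most the sum of their five terms $\langle\theta_j-v_{ij}\rangle$.

Moreover, $\langle\theta_j-p_j\rangle=0$ if five of the other $s-5$ references have $v_{ij}\succeq\theta_j$. This has probability at least $9/10$. The conditional expectation of $L$ is therefore at most $5D/10$. So $L\le D$ with conditional probability at least $1/2$, including when $D=0$. This proves (5).

With probability at least $1/128$, both (4) and $L\le D$ hold. Fix references for which they do. Steps 2 and 3 are now independent.

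**Step 2 supplies distinct owners.** We use the random-graph argument familiar from cuckoo hashing [10]. By (4), $\sum_jo_j/\xi_j\le Ck$. Without the cutoff, step 2 would use at most $2Ck\le n/10$ queries in expectation. So it aborts with probability at most $1/10$.

Ignore the cutoff, and view each sampled pair as an edge of a multigraph on $H$. Put
$$\rho=\sum_j\frac{o_j}{|E_j|}\le\frac{2Ck}{n}\le\frac1{10}.$$
Take a sequence of $q$ distinct edges, belonging to cells $j_1,\dots,j_q$, and choose which sample of each edge is its head. All $2q$ endpoints are independent. So the probability that each head equals the next tail, cyclically, is at most $\prod_{a=1}^q1/|E_{j_a}|$.

The probability of any cycle, including loops and parallel edges, is thus at most $\sum_{q\ge1}(2\rho)^q\le1/4$. With probability at least $1/2$, step 2 finishes and the graph is a forest.

In that case, root each tree and assign each edge its child endpoint. This gives cell $j$ a set of $o_j$ *owners* in $E_j$, with all owners distinct. There are $\sum_jo_j\ge m$ owners in total.

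**Step 3 supplies surplus.** Put $T=\langle1-|p|\rangle$ and $A=\{i\in H:D_i\ge D\}$, so $|A|\ge n/4$. For $i\in A$, let $J_i=\{j:v_{ij}\succ\theta_j\}$. Since $\sum_jv_{ij}=1$,
$$
\begin{aligned}
\sigma(1-|p|)&=\sum_{j\in J_i}\sigma(v_{ij}-p_j)+\sum_{j\notin J_i}\sigma(\theta_j-p_j)-D_i\\
&\le\sum_{j\in J_i}\langle v_{ij}-p_j\rangle+L-D_i .
\end{aligned}
$$
As $L\le D\le D_i$, we obtain $\sum_{j\in J_i}\langle v_{ij}-p_j\rangle\ge T$.

Apply Lemma 8 with $\omega_i=1$ and with $S_i$ the slots of the cells in $J_i$. With probability at least $1/336$, it gives a matching $M$ with
$$\sum_{(i,t)\in M}\sigma(\widehat V_{it}-\pi_t)\ge2T. \tag{6}$$

**Assembling the market.** For each $(i,t)\in M$, give agent $i$ half of slot $t$, with credit $\widehat V_{it}/2\le320/m$. A fraction $\psi_j\ge1/2$ of cell $j$ remains. Divide it equally among the cell's owners, giving each the credit $\psi_jp_j/o_j\le1/m$. If an agent has both roles, add its fractions and its credits. Then (M1) holds.

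By (6), the total credit satisfies
$$B=|p|+\tfrac12\sum_{(i,t)\in M}(\widehat V_{it}-\pi_t)\succeq1.$$
For cakes, divide all credits by $B\ge1$. For chores, spread the missing credit $1-B\in[0,1]$ equally over the owners, which adds at most $1/m$ to each. Either change preserves (M1) and gives (M2).

Each agent's total credit is at most $322/m\le1/(96k)$, which is (M3). Column $j$ has at most $o_j+z_j\le2z_j$ nonzero entries, each at least $1/(2z_j)$. So (M4) holds with $N_j=2z_j$, because $\sum_jN_j^4\le16Ck\le n$.

Every pair used was evaluated in step 2 or 3. The success probability is at least $\frac1{128}\cdot\frac12\cdot\frac1{336}$. ∎

## 7. Trading with the market

We now finish the proof of Proposition 6. If no market was found, the trial fails. Otherwise, fix the market $(y,b)$ that the protocol found, with its vector $N$.

Define new prices $p_j=\sum_ib_{ij}$, so that $|p|=1$. The trial probes each agent outside $H$ once at these prices. In this section we use the slots defined by the new $p$ and $m=k$. There are at most $3k$ of them.

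Let $w$ be the smallest entitlement in $H$. Then $1/(nR)\le w\le2/n$. Put
$$\lambda=48kw,\qquad d_i=w_i/\lambda.$$
We have $48k/(nR)\le\lambda\le1/2$. An agent retires if its credit is exactly $d_i$. Agents in $H$ have $d_i\ge1/(48k)$, and
$$\frac1{48kR}\le d_i\le\frac1{48k}\qquad(i\notin H). \tag{7}$$

Both $(V_{it})_t$ and $(\pi_t)_t$ are probability vectors. Let $\Delta_i\le1$ be their total variation distance:
$$\Delta_i=\sum_t\max\{0,V_{it}-\pi_t\}=\sum_t\max\{0,\pi_t-V_{it}\}.$$
Split the agents outside $H$ at a median $T$ of the numbers $d_i\Delta_i$. This gives disjoint sets $A$ and $A'$, each of size at least $n/5$, with $d_i\Delta_i\ge T$ on $A$ and $d_i\Delta_i\le T$ on $A'$.

In a *trade*, agent $i$ takes a fraction $\varphi$ of a slot $t$ that it hit and receives a credit $u_i$ with $\varphi V_{it}\succeq u_i$. The *profit* of the trade is $\sigma(u_i-\varphi\pi_t)$. Profits from $A$ will pay for retirements in $A'$.

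### Profitable trades

Apply Lemma 8 to $A$ with $\varepsilon=1$, $\omega_i=d_i$, and $S_i$ the set of all slots. Here $U=2/k$. With probability at least $1/336$ we obtain a matching $M$ as in the lemma.

For $(i,t)\in M$, make the trade with
$$\varphi=kd_i/4,\qquad u_i=\varphi\widehat V_{it}\le d_i/2.$$
By (7), $\varphi\in[1/(192R),1/192]$. These trades have total profit at least
$$\frac k4\cdot\frac T{160}=\frac{kT}{640}. \tag{8}$$

### Retiring trades

Here the two problems differ by exchanging value and price. For $i\in A'$ put
$$(Y_{it},Y'_{it})=\begin{cases}(V_{it},\pi_t)&\text{for cakes},\\(\pi_t,V_{it})&\text{for chores}.\end{cases}$$
Call slot $t$ *suitable* for $i$ if
$$Y_{it}\ge\frac1{12k}\qquad\text{and}\qquad Y'_{it}-Y_{it}\le4\Delta_iY_{it}.$$
Under the probability vector $(Y_{it})_t$, slots failing the first condition have mass at most $3k/(12k)=1/4$. Slots failing the second have mass at most $1/4$, by the definition of $\Delta_i$; if $\Delta_i=0$ there are none. So the suitable slots have mass at least $1/2$.

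Put $r_{it}=kY_{it}/(2n)$ for suitable pairs, and $r_{it}=0$ otherwise. By (3), $\Pr[i\text{ hits }t]\ge Y_{it}/4\ge r_{it}$ and $\sum_ir_{it}\le1/2$. Randomly discard hits to obtain proposals with these probabilities, and apply Lemma 7 with all gains equal to 1. Here
$$G\ge\frac n5\cdot\frac k{2n}\cdot\frac12=\frac k{20}.$$
So with probability at least $1/336$, at least $k/80$ agents of $A'$ hit distinct suitable slots. Since $A$ and $A'$ are disjoint, this event is independent of the event giving (8).

Select $\lfloor k/2560\rfloor$ of these pairs $(i,t)$. For each, put
$$W=\begin{cases}\min\{V_{it},1/k\}&\text{for cakes},\\\max\{V_{it},\pi_t\}&\text{for chores},\end{cases}$$
and make the trade with $\varphi=d_i/W$ and $u_i=d_i$. It is valid because $V_{it}\succeq W$. Suitability and $\pi_t\le1/k$ give $1/(12k)\le W\le5/k$. By (7), $\varphi\in[1/(240R),1/4]$.

The profit of this trade satisfies
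$$d_i\,\frac{\sigma(W-\pi_t)}{W}\ge-4d_i\Delta_i\ge-4T.$$
To check the first inequality for cakes, note that the profit is nonnegative if $W=1/k$, and that suitability gives the bound if $W=V_{it}$. For chores, $W-\pi_t\le4\Delta_i\pi_t\le4\Delta_iW$.

The retiring trades therefore lose at most $4T\cdot k/2560=kT/640$. By (8), the total profit of all trades is nonnegative.

### The resulting allocation

Each slot is used by at most two trades, each taking at most a quarter of it. So a fraction $\psi_j\ge1/2$ of cell $j$ is untraded. Define a fractional allocation $x$ and credits $u$ as follows.

- An agent that trades for a fraction $\varphi$ of a slot of cell $j$ gets $x_{ij}=\varphi/z_j$ and the credit of its trade.
- An agent $i\in H$ gets $x_{ij}=\psi_jy_{ij}$ and $u_i=\sum_j\psi_jb_{ij}$.
- All other entries and credits are zero.

We check the required properties.

**(a)** By (M1) and the definition of a trade, $\sum_jx_{ij}v_{ij}\succeq u_i$ for every $i$.

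**(b)** Since the total profit is nonnegative,
$$\sum_iu_i=\sum_j\psi_jp_j+\sum_{\text{trades}}u_i=1+\sum_{\text{trades}}(u_i-\varphi\pi_t)\succeq1.$$

**(c)** Exactly $\lfloor k/2560\rfloor$ agents retire. Every other agent has $u_i\le d_i/2$; for agents in $H$ this follows from (M3). For a small absolute constant $c>0$ and all $n\ge n_0$, we have $cn\le\lfloor k/2560\rfloor\le n/2$ and $\lambda\ge c/R$.

**Sparsity.** Column $j$ has at most $N_j+2z_j$ nonzero entries, each at least $\min\{1/(2N_j),\,1/(240Rz_j)\}$. So $x$ is $(N',R)$-sparse with $N'_j=240(N_j+z_j)$. By (M1), (M3) and (M4), $kp_j\le N_j$. Hence $z_j\le1+k\mu_j+N_j$. Now (2) and (M4) give
$$\sum_j(N'_j)^4\le C'n$$
for an absolute constant $C'$.

### Completing the round

At the end of a trial, the protocol searches for a pair $(x,u)$ with these four properties, where $x$ is supported on evaluated pairs. It enumerates $N'$, the support and the set of retiring agents, and solves a linear feasibility problem for each choice. This uses no queries. Any pair it finds is valid, whether or not the events in our analysis occurred.

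Every trial uses $O(n)$ queries. We have shown that it succeeds with probability at least an absolute positive constant. Repeating independent trials until one succeeds therefore costs $O(n)$ expected queries.

Finally, Corollary 5 converts $x$ into an allocation $X$ of size $O(n)$ with $v_i(X_i)\succeq u_i$, using $O(n\log(2R))$ expected queries. This proves Proposition 6, and with it Theorems 1 and 2. ∎
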